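\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mC}{\mathcal C}
\newcommand{\mD}{\mathcal D}
\newcommand{\mO}{\mathcal O}
\newcommand{\mU}{\mathcal U}
\newcommand{\mX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}

\title{Arnold diffusion without a cusp in chains of rotators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a global form of Arnold diffusion for a priori stable chains, with constants independent of the number of degrees of freedom. Let
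$$H=\tfrac12|p|^2+V(\theta,t),\qquad \theta\in\T^N,\ p\in\R^N,\ t\in\T,$$
where the interactions in $V$ decay with the distance between sites. For a residual set of $V$ in a ball of fixed radius, all the actions but $O(\log(1/\|V\|))$ of them can follow any prescribed path, up to an error $O(\|V\|^{1/2})$. In particular, a drift of any prescribed size occurs on an open and dense subset of the ball, outside a core of size $16^{-N}$. No direction of perturbation is excluded, and the radius does not depend on the direction.

The proof is variational. The dominant harmonic of $V$ creates a resonance which is shielded by distance from the drifting sites. The other resonances met along the path never have to be analysed.
\end{abstract}

\section{Introduction}

We study the time-periodic Hamiltonian
$$H(\theta,p,t)=\tfrac12|p|^2+V(\theta,t),\qquad(\theta,p,t)\in\T^N\times\R^N\times\T,\quad \T=\R/\Z,$$
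where the indices $i\in\Lambda=\{1,\dots,N\}$ are the sites of a chain. Functions of $t$ alone do not affect the motion, and we work modulo such functions. Thus
$$V=\sum_\kappa V_\kappa\,e^{2\pi i(k\cdot\theta+lt)},\qquad \kappa=(k,l)\in(\Z^N\setminus0)\times\Z.$$
Let $\supp\kappa=\{i:k_i\ne0\}$, and let $d(\kappa)$ be the number of sites of the smallest interval containing $\supp\kappa$. We set
$$w(\kappa)=2^{d(\kappa)}(1+|l|)\prod_i(1+|k_i|),\qquad \|V\|_r=\sup_\kappa w(\kappa)^r|V_\kappa|.$$
These norms measure the interaction per site. We say that $V$ has \emph{range} $R$ if $V_\kappa=0$ whenever $d(\kappa)>R$. For example, if $V=\sum_iV_i(\theta_i,\dots,\theta_{i+R-1},t)$, then $\|V\|_{50}\le C(R)\max_i\|V_i\|_{C^{q}}$ with $q=50(R+1)+1$, for every $N$.

The space $\mX$ of potentials is either $C^\infty(\T^{N+1})$, or the Banach space of real $V$ such that $w(\kappa)^{50}|V_\kappa|\to0$, with the norm $\|\cdot\|_{50}$. All statements hold for both choices. We put $\mB=\{V\in\mX:\|V\|_{50}<\eps_0\}$.

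\begin{mthm}\label{main}
There exist absolute constants $\eps_0,C_0>0$ such that, for every $N$, a residual set of potentials $V\in\mB$ has the following property. There is an interval $J\subset\Lambda$ with
$$|J|\le\tfrac14\log_2(1/\|V\|_5)$$
such that, for every continuous path $c:[0,\infty)\to\R^{\Lambda\setminus J}$, there are an orbit $(\theta(t),p(t))$ and an increasing homeomorphism $\sigma$ of $[0,\infty)$ satisfying
\begin{equation}\label{shadow}
|p_i(t)-c_i(\sigma(t))|\le C_0\|V\|_5^{1/2}\qquad(t\ge0,\ i\notin J).
\end{equation}
\end{mthm}

\begin{mcor}\label{cor}
Let $\mB^*=\{V\in\mB:\|V\|_5>16^{-N}\}$. For every $\ell>0$, the potentials which admit an orbit with $|p(T)-p(0)|>\ell$ for some $T$ form an open and dense subset of $\mB^*$. A residual subset of $\mB^*$ admits an orbit with $|p(t)|\to\infty$.
\end{mcor}

The corollary is of interest when $N$ is large. The excluded core $\mB\setminus\mB^*$ consists of potentials of $C^2$ norm $O(N16^{-N})$. Near potentials of finite range there is no core at all.

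\begin{mthm}\label{range}
Every nonzero $V_0\in\mB$ of range $R$ has a neighbourhood in $\mX$ in which a residual set of potentials satisfies the conclusion \eqref{shadow} of Theorem \ref{main}, with a fixed interval $J$ of at most $3R-2$ sites.
\end{mthm}

The main point is that $\eps_0$ depends neither on the direction of $V$, nor on the path, nor on $N$. For a fixed amplitude, the number of actions which we do not control stays bounded as $N\to\infty$.

Arnold \cite{Ar} discovered the instability in an example and conjectured that it is typical. For a priori stable systems, Mather \cite{Ma2} formulated genericity in terms of \emph{cusp residual} sets: the direction $H_1$ of the perturbation $\eps H_1$ is generic, and $\eps$ is below a threshold $\eps_0(H_1)$, for which no uniform lower bound is available. In this framework Bernard, Kaloshin and Zhang \cite{BKZ} obtained, in any dimension, a drift of some length $\ell(H_1)>0$ between two strong double resonances. Such resonances were crossed by Kaloshin and Zhang \cite{KZ} for two and a half degrees of freedom, and by Cheng and Xue \cite{CX} in any dimension. The recent preprint of Gulkanov \cite{Gu} treats analytic autonomous systems without convexity. In all these works the threshold depends on the direction and on the dimension. Du \cite{Du}, motivated by Mather's escape conjecture \cite{Ma1}, proved an open and dense result without a cusp for twist maps, but in the $C^{1,\alpha}$ topology on potentials. On lattices, diffusion along prescribed itineraries was obtained by Kaloshin, Levi and Saprykina \cite{KLS} and by Giuliani and Guardia \cite{GG}, for pendula with specially chosen couplings. To our knowledge, the statements above are the first generic ones for smooth a priori stable systems with a threshold that is uniform in the direction and in the dimension.

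Several ingredients come from earlier work. The picture of one chaotic spot driving the rest of a chain is familiar in physics, see \cite{Ba}. Weights adapted to a spatial structure appear in \cite{Po}, and lower bounds on Fourier coefficients are used to describe simple resonances in \cite{BiC}. Our orbits are built by the variational form of Arnold's mechanism \cite{Bs,CY,Be}. Generic uniqueness of minimizing measures is due to Ma\~n\'e \cite{Mn}, and our use of convexity in the potential is close in spirit to \cite{BC}. We give complete proofs of the versions that we need.

\subsection{Reduction to a shielded resonance}

We consider the following \emph{data}: a primitive vector $\kappa_0=(k_0,l_0)\in\Z^{N+1}$ with $k_0\neq0$, a set of sites $J$ containing $I:=\supp\kappa_0$, a number $x_0$, and numbers
$$W\ge w(\kappa_0),\qquad 0<A\le\eps_0W^{-45}.$$
We set
$$a=AW^{-5},\qquad\rho=W^{-5}/200,\qquad x=k_0\cdot\theta+l_0t-x_0.$$
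Let $U(x)$ be the sum of the harmonics of $V$ proportional to $\kappa_0$, and let $P=\max U-U$.

\begin{hyp}\label{H}
The potential $V$ satisfies:
\begin{itemize}
\item[(H1)] $\sup\{w(\kappa)^5|V_\kappa|:\supp\kappa\cap J\ne\emptyset\}<2A$.
\item[(H2)] The sum of $|V_\kappa|$ over all $\kappa$ whose support meets both $I$ and $\Lambda\setminus J$ is less than $10^{-6}AW^{-14}$.
\item[(H3)] $P(x)>a$ for $|x|\le3\rho$.
\end{itemize}
\end{hyp}

For given data these conditions define an open set $\mO\subset\mX$. They say nothing about the maxima of $U$, which may be degenerate or multiple. They put no restriction on the harmonics supported outside $J$, which need not even be small.

\begin{prop}\label{select}
Every nonzero $V_0\in\mB$ satisfies Hypothesis \ref{H} for some data in which $A=\|V_0\|_5$ and $J$ is an interval with $|J|\le\frac14\log_2(1/(2A))$. If $V_0$ has range $R$, one can instead require $|J|\le3R-2$.
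\end{prop}

\begin{thm}\label{shielded}
Let $\eps_0$ be a small enough absolute constant. For any data, a residual set of potentials $V\in\mO$ has the following property: every continuous path $c:[0,\infty)\to\R^{\Lambda\setminus J}$ is followed by an orbit in the sense of \eqref{shadow}.
\end{thm}

\subsection{Deduction of the main results from Proposition \ref{select} and Theorem \ref{shielded}}

For each nonzero $V_0\in\mB$, take the data of Proposition \ref{select} and consider the neighbourhood $\mO\cap\mB\cap\{\|V\|_5<2A\}$ of $V_0$. By Theorem \ref{shielded}, the conclusion of Theorem \ref{main} holds on a residual subset of it. Since $\mX$ is separable and metrizable, countably many such neighbourhoods cover $\mB\setminus\{0\}$. This proves Theorem \ref{main}. The second choice of $J$ in Proposition \ref{select} gives Theorem \ref{range}.

On $\mB^*$ we have $|J|<N$, so Theorem \ref{main} applies to a path going to infinity. The existence of an orbit with $|p(T)-p(0)|>\ell$ is an open condition. Corollary \ref{cor} follows.\qed

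\subsection{Proof of Theorem \ref{shielded}}

We fix the data, and we reduce the proof to three results which are established in Sections \ref{s:loc}, \ref{s:bar} and \ref{s:gen}. There is no normally hyperbolic cylinder in the argument. Its role is played by a constraint on $x$, which turns out to be inactive.

\subsubsection{Localization in a cell}

Lemma \ref{dio} below provides a vector $\omega\in\R^J$ with $k_0\cdot\omega+l_0=0$ which is Diophantine in the other relevant directions. We call $c\in\R^N$ \emph{admissible} if $c_j=\omega_j$ for all $j\in J$. The other coordinates of $c$ are arbitrary. The Lagrangians
$$L_c(\theta,v,t)=\tfrac12|v-c|^2-V(\theta,t)$$
all have the same extremals, namely the orbits of $H$, with $p=v$.

Let $\Gamma=\{(m,n)\in\Z^{N+1}:k_0\cdot m+l_0n=0\}$, and define the \emph{cell}
$$\mD=\{(\theta,t)\in\R^{N+1}:-3\rho\le x\le1+3\rho\}/\Gamma.$$
It is compact, and $x$ is a real-valued function on it. The sets $\{|x|\le3\rho\}$ and $\{|x-1|\le3\rho\}$ are the two \emph{bands} of $\mD$. They have the same projection in $\T^{N+1}$. The projection is injective on
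$$K=\{2\rho\le x\le1-2\rho\}\subset\mD,$$
and we also regard $K$ as a subset of $\T^{N+1}$.

An \emph{arc} is an $H^1$ curve $t\mapsto(\gamma(t),t)$ in $\mD$. It is \emph{minimizing} if it minimizes $\int L_c$ among the arcs with the same endpoints and the same duration. By the direct method, a minimizing arc exists as soon as there is a competitor. We set
$$\tau=300\,W^5A^{-1/2}.$$

\begin{thm}\label{loc}
Let $V\in\mO$, let $c$ be admissible, and let $\gamma$ be a minimizing arc of duration at least $\tau$. The following hold, with an absolute constant $C$.
\begin{enumerate}
\item For $j\in J$, the mean of $|\dot\gamma_j-c_j|^2$ on any interval of length $A^{-1/2}$ is at most $CW^4A$. For $j\notin J$, its mean on any interval of length $\|V\|_5^{-1/2}$ is at most $C\|V\|_5$. Both lengths are at most $\tau$. Moreover, $x$ varies by at most $\rho/4$ in a unit of time.
\item Every interval of length $\tau$ contains a time at which $P(x)<a/2$. In particular, the arc cannot stay in a band for a time $\tau$.
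\item Let $b\in[-2\rho,3\rho]$. If $x\in[b,1-b]$ at two times, then $x\in(b-\rho,1-b+\rho)$ between these times.
\end{enumerate}
\end{thm}

\subsubsection{Barrier functions}

Let $-\alpha(c)=-\alpha(c,V)$ be the infimum of the mean value of $L_c$ along closed arcs. The \emph{action} of an arc is $\int(L_c+\alpha(c))\,dt$. Let $\Sigma=\mD\cap\{t=0\bmod1\}$ and $n_0=\lceil\tau\rceil$. For $\xi,\xi'\in\Sigma$ and an integer $n\ge n_0$, we denote by $\mA^n_c(\xi,\xi')\in\R\cup\{+\infty\}$ the least action of an arc of duration $n$ from $\xi$ to $\xi'$. We set
$$\Phi_c=\inf_{n\ge n_0}\mA^n_c.$$
Let $\mC$ be the countable set of admissible classes whose coordinates outside $J$ are rational.

\begin{thm}\label{bar}
There is a dense $G_\delta$ set $\mU\subset\mO$ such that, for $V\in\mU$ and $c\in\mC$, there is a point $z_c\in K\cap\Sigma$ for which the functions
$$u^-_c=\Phi_c(z_c,\cdot),\qquad u^+_c=\Phi_c(\cdot,z_c)$$
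are Lipschitz and have the following properties.
\begin{enumerate}
\item The infima defining $u^\pm_c$ are approached by arcs of arbitrarily long duration. For each $\eps>0$ there are $n_2\ge n_1\ge n_0$ such that
$$\Big|\min_{n_1\le n\le n_2}\mA^n_c(\xi,\xi')-u^+_c(\xi)-u^-_c(\xi')\Big|\le\eps\qquad(\xi,\xi'\in\Sigma).$$
\item Modulo additive constants, $u^\pm_c$ do not depend on the choice of $z_c$, and they depend continuously on $V\in\mU$ in the uniform norm.
\item If $V'\in\mO$ coincides with $V$ on $K$, then $V'\in\mU$, the number $\alpha(c)$ is the same for $V$ and $V'$, and the same point $z_c$ can be used.
\end{enumerate}
\end{thm}

\subsubsection{Transitions and diffusing orbits}

Let $S=\{y\in\T^N:\operatorname{dist}(x(y,0),\Z)\le\rho\}$. A point $y\in S$ has two preimages in $\Sigma$. We call $y^-$ the one with $|x|\le\rho$, and $y^+$ the one with $|x-1|\le\rho$. For $V\in\mU$ and $c,c'\in\mC$, we define on $S$ the function
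$$F_{c,c'}(y)=u^-_c(y^+)+u^+_{c'}(y^-).$$
On a ball of radius less than $1/2$, the function
$$\tilde F_{c,c'}(y)=F_{c,c'}(y)+(c-c')\cdot y$$
is well defined up to a constant. We say that there is a \emph{transition} $c\to c'$ if there is a nonempty open set $O$, whose closure lies in such a ball and in the interior of $S$, with
$$\min_{\partial O}\tilde F_{c,c'}>\min_{\bar O}\tilde F_{c,c'}.$$

\begin{thm}\label{gen}
Let $\hat c,\hat c'\in\mC$. Consider the set of $V\in\mU$ for which there is an integer $q\geq1$ such that the points $c_j=\hat c+\frac jq(\hat c'-\hat c)$ satisfy $c_0\to c_1\to\dots\to c_q$. This set is open and dense in $\mU$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{shielded}]
The intersection of the sets of Theorem \ref{gen} over all pairs $(\hat c,\hat c')$ is residual in $\mO$. Fix $V$ in this intersection, and write $B=\|V\|_5$.

We first show that an infinite sequence $c_0\to c_1\to\cdots$ is followed by an orbit. Let $O_j$ be the open set of the transition $c_{j-1}\to c_j$, and let $\beta_j>0$ be the difference between the two minima. Choose $\eps_j>0$ with $2(\eps_{j-1}+\eps_j)<\beta_j$. Let $h_j=\min_{n_1\le n\le n_2}\mA^n_{c_j}$ be given by Theorem \ref{bar}(1) with $\eps=\eps_j$. Fix $Q\geq2$ and $y_0,y_Q\in S$, and minimize
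\begin{equation}\label{chain}
\sum_{j=0}^{Q-1}h_j(y_j^-,y_{j+1}^+)+\sum_{j=1}^{Q-1}(c_{j-1}-c_j)\cdot y_j
\end{equation}
over $y_j\in\bar O_j$, $1\le j<Q$. As a function of $y_j$ alone, \eqref{chain} equals $\tilde F_{c_{j-1},c_j}(y_j)$ plus a constant, up to an error at most $\eps_{j-1}+\eps_j$. Hence $y_j\in O_j$ at the minimum.

Take minimizing arcs which realize the terms $h_j$, project them to $\T^N$, and concatenate them. By Theorem \ref{loc}(3) with $b=-\rho$, they avoid $\partial\mD$. A small variation of the resulting curve, with fixed endpoints, therefore gives a competitor in \eqref{chain}. On such variations the value of the competitor differs from $\int(\frac12|\dot\gamma|^2-V)\,dt$ by a constant, because the terms $(c_{j-1}-c_j)\cdot y_j$ cancel the boundary terms of $\int c_j\cdot\dot\gamma$. So the curve is an orbit.

We have $|\dot p_i|\le16\pi B$ by \eqref{sum} below. With Theorem \ref{loc}(1), this gives $|p_i-(c_j)_i|\le C\sqrt B$ for $i\notin J$ along the whole $j$-th arc. The duration of that arc lies in a finite set independent of $Q$. Letting $Q\to\infty$ along a subsequence, we obtain an orbit which has the same property for every $j$.

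Finally, let a path $c$ be given. Choose $0=\sigma_0<\sigma_1<\dots\to\infty$ such that each coordinate of $c$ varies by at most $\sqrt B$ on $[\sigma_m,\sigma_{m+1}]$. Choose $\hat c_m\in\mC$ whose coordinates outside $J$ are within $\sqrt B$ of those of $c(\sigma_m)$. Join $\hat c_m$ to $\hat c_{m+1}$ by the transitions of Theorem \ref{gen}, and let $\sigma$ map the corresponding interval of time affinely onto $[\sigma_m,\sigma_{m+1}]$. The orbit constructed above satisfies \eqref{shadow}.
\end{proof}

\subsection{What remains open}

We do not prove that diffusion is open and dense in a full neighbourhood of $V=0$ for fixed $N$. A potential in the core may be dominated by a harmonic which involves every site, and then no site is shielded. The actions in $J$ do not drift, and we give no estimate on the time. We treat neither perturbations depending on $p$ nor genericity within the autonomous class. In Theorem \ref{range}, the generic potentials near $V_0$ are not required to have finite range.

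\section{Choice of the resonance}

We will repeatedly use that $|k|_1\le w(\kappa)$ and $d(\kappa)\le\log_2w(\kappa)$, and that for each site $i$
\begin{equation}\label{sum}
\sum_{\kappa:\,k_i\ne0}w(\kappa)^{-2}\le b_0\sum_{d\ge1}d\,(b_0/4)^d<8,\qquad b_0=\sum_{n\in\Z}(1+|n|)^{-2}=\frac{\pi^2}3-1.
\end{equation}
Here $d$ bounds the number of intervals of $d$ sites which contain $i$. For any data we have $|I|\le W$ and $|k_0|\le W$.

\begin{proof}[Proof of Proposition \ref{select}]
Let $A=\|V_0\|_5$. This supremum is attained at some $\kappa_*$. Put $W=w(\kappa_*)$, and let $\kappa_0$ be the primitive vector of which $\kappa_*$ is a positive multiple. Then $W\ge w(\kappa_0)$. Moreover $|(V_0)_{\kappa_*}|=AW^{-5}=a$, so $AW^{45}\le\|V_0\|_{50}<\eps_0$. Condition (H1) holds for any $J$.

The function $U$ has a Fourier coefficient of modulus $a$, so $\osc U\ge2a$. By \eqref{sum}, $|U'|\le16\pi A<51A$. Choose $x_0$ so that $U$ is minimal at $x=0$. For $|x|\le3\rho$ we get $P\ge2a-153A\rho>a$, which is (H3).

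Let $J$ be the set of sites at distance at most $D=\lceil5\log_2W\rceil+8$ from the smallest interval containing $I$. A harmonic which meets both $I$ and $\Lambda\setminus J$ has $w(\kappa)\ge2^D$. The sum in (H2) is therefore at most
$$8|I|A\,2^{-3D}\le 2^{-21}AW^{-14}<10^{-6}AW^{-14}.$$
If $\eps_0\le2^{-73}$, then
$$|J|\le11\log_2W+18\le\tfrac{11}{45}\log_2(\eps_0/A)+18\le\tfrac14\log_2(1/(2A)).$$
If $V_0$ has range $R$, take $D=R-1$ instead. The sum in (H2) then vanishes, and $|J|\le3R-2$.
\end{proof}

\begin{lem}\label{dio}
For any data there is $\omega\in\R^J$ such that $k_0\cdot\omega+l_0=0$ and
$$|k\cdot\omega+l|\ge\frac1{32W^2w(\kappa)^2}$$
for every $\kappa$, not proportional to $\kappa_0$, whose support meets $I$ and is contained in $J$.
\end{lem}

\begin{proof}
Fix $i\in I$. Let $\omega_j$ range over $[0,1]$ for $j\in J\setminus\{i\}$, and determine $\omega_i$ by the resonance relation. Then
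$$k_{0,i}(k\cdot\omega+l)=\sum_{j\ne i}(k_{0,i}k_j-k_ik_{0,j})\,\omega_j+(k_{0,i}l-k_il_0).$$
The coefficients are integers, and they are not all zero. Hence, for $\eta\le1/W$, the set $\{|k\cdot\omega+l|<\eta\}$ has measure at most $2\eta W$. By \eqref{sum}, the total measure to be excluded is at most $8|I|/(16W)\le1/2$.
\end{proof}

\section{Localization of minimizing arcs}\label{s:loc}

We prove Theorem \ref{loc}. In this section $C$ denotes absolute constants. Every comparison below modifies either a single site, or only the sites of $I$ during a time at most $\tau$. This is why nothing depends on $N$.

By (H1) and \eqref{sum}, the harmonics involving a given site of $J$ have total modulus at most $16A$. In particular $0\le P\le32A$.

\subsection{Velocities}

Let $\Delta$ be a time interval with $A^{-1/2}\le|\Delta|\le2A^{-1/2}$, and let $j\in J\setminus I$. Replace $\gamma_j$ on $\Delta$ by an affine function with the same endpoints modulo $1$, whose slope is within $1/|\Delta|$ of $c_j$. This gives an arc with the same endpoints in $\mD$, and it changes the potential by at most $32A$ at each time. By minimality, the mean of $|\dot\gamma_j-c_j|^2$ on $\Delta$ is at most $CA$.

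For $j\notin J$ the same argument applies with $\|V\|_5$ in place of $A$. Since $a<\osc U\le16\|V\|_5$, we have $\|V\|_5^{-1/2}\le\tau$.

We now treat the block $\gamma_I=(\gamma_j)_{j\in I}$. We replace it on $\Delta$ by an affine motion whose final point is shifted by a vector of the lattice $\Z^I\cap k_0^\perp$. The function $x$ becomes affine with the same endpoint values, so the new curve is in $\mD$. The lattice contains the vectors $k_{0,i}e_j-k_{0,j}e_i$, which have length at most $W$ and span $k_0^\perp\subset\R^I$. Its covering radius is thus at most $W^2$. The increment of $x$ is at most $2$. We can therefore arrange that the new displacement differs from $|\Delta|\omega_I$ by at most $W^2+2$. The potential changes by at most $32A|I|$. It follows that
\begin{equation}\label{block}
\frac1{|\Delta|}\int_\Delta|\dot\gamma_I-\omega_I|^2\le CW^4A.
\end{equation}
By subdivision, the bounds for $j\in J$ hold on every interval of length at least $A^{-1/2}$.

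Since $\dot x=k_0\cdot(\dot\gamma_I-\omega_I)$, the variation of $x$ in a unit of time is at most
$$CW^3A^{1/4}\le C\eps_0^{1/4}W^{-8}\le\rho/4$$
if $\eps_0$ is small. This proves (1).

\subsection{Comparison with a pendulum}

We set $M=|k_0|^{-2}\in[W^{-2},1]$ and $\eta=10^{-5}AW^{-14}$.

\begin{lem}\label{pend}
Let $\Delta$ be an interval of length $\tau$ in the domain of $\gamma$. Let $\tilde x:\Delta\to[-3\rho,1+3\rho]$ be an $H^1$ function with the same endpoint values as $x$, such that $\int_\Delta|\dot{\tilde x}|\le\int_\Delta|\dot x|+4$. Then
$$\int_\Delta\big(\tfrac12M\dot x^2+P(x)\big)\le\int_\Delta\big(\tfrac12M\dot{\tilde x}^2+P(\tilde x)\big)+\eta\tau.$$
\end{lem}

\begin{proof}
We compare $\gamma$ with the arc $\tilde\gamma=\gamma+M(\tilde x-x)k_0$. The kinetic energy $\frac12|v-c|^2$ is the sum of $\frac12M\dot x^2$ and of a part orthogonal to $k_0$, which is the same for both arcs. The harmonics proportional to $\kappa_0$ contribute $P$, up to a constant. The harmonics whose support misses $I$ take the same values on both arcs. By (H2), those which meet both $I$ and $\Lambda\setminus J$ contribute a difference at most $2\cdot10^{-6}AW^{-14}\tau$.

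The remaining harmonics are those of Lemma \ref{dio}. For each of them, put $\Omega_\kappa=k\cdot\omega+l$ and $e_\kappa=e^{2\pi i(k\cdot\gamma+lt)}$. Then
$$\int_\Delta e_\kappa=\frac{[e_\kappa]_{\partial\Delta}}{2\pi i\,\Omega_\kappa}-\frac1{\Omega_\kappa}\int_\Delta k\cdot(\dot\gamma-\omega)\,e_\kappa.$$
The same identity holds for $\tilde\gamma$, with the same boundary term. For $j\in J$, the means on $\Delta$ of $|\dot\gamma_j-\omega_j|$ and of $|\dot{\tilde\gamma}_j-\omega_j|$ are at most $CW^2\sqrt A$. For $\tilde\gamma$ this follows from \eqref{block} and from the assumption on $\tilde x$. By (H1), Lemma \ref{dio} and \eqref{sum},
$$\sum_\kappa\frac{|V_\kappa|\,|k|_1}{|\Omega_\kappa|}\le64AW^2\cdot8|I|\le512AW^3.$$
These harmonics thus contribute a difference at most
$$CW^5A^{3/2}\tau\le C\sqrt{\eps_0}\,AW^{-17}\tau.$$
For small $\eps_0$ the two errors add up to at most $\eta\tau$. The lemma follows from the minimality of $\gamma$.
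\end{proof}

\subsection{Confinement}

\begin{proof}[Proof of Theorem \ref{loc}(2)]
Suppose that $P(x)\ge a/2$ on an interval $\Delta$ of length $\tau$. Let $\tilde x$ go affinely to a zero of $P$ in $[0,1]$ in time $A^{-1/2}$, wait there, and go to the final value of $x$ in time $A^{-1/2}$. Each of the two moves has length at most $2$ and costs at most $2\sqrt A+32\sqrt A$. Since $a\tau=300\sqrt A$ and $\eta\le a/4$, Lemma \ref{pend} gives $150\sqrt A\le68\sqrt A+75\sqrt A$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}(3)]
If the statement fails, there is an interval $[t_1,t_2]$ with $x(t_1)=x(t_2)$, on which the arc stays in one band and $x$ oscillates by at least $\rho$. By (H3) we have $P(x)>a$ on this interval, and by (2) its length is less than $\tau$. Enclose it in an interval $\Delta$ of length $\tau$, and choose $t_0\in\Delta$ with $P(x(t_0))<a/2$.

Define $\tilde x$ by deleting the loop $x|_{[t_1,t_2]}$ and inserting a pause of the same duration at $x(t_0)$. This lowers the pendulum action by at least
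$$\int_{t_1}^{t_2}\big(\tfrac12M\dot x^2+\tfrac a2\big)\ge\sqrt{Ma}\int_{t_1}^{t_2}|\dot x|\ge2\rho\sqrt{Ma}\ge10^{-2}\sqrt A\,W^{-17/2}.$$
This exceeds $\eta\tau=3\cdot10^{-3}\sqrt A\,W^{-9}$, which contradicts Lemma \ref{pend}.
\end{proof}

Applying (2), and then (3) with $b=3\rho$, we obtain:

\begin{lem}\label{middle}
A minimizing arc of duration at least $2\tau$ lies in $K$, except possibly during its first and its last $\tau$ units of time.
\end{lem}

\section{Barrier functions}\label{s:bar}

We prove Theorem \ref{bar}. From now on, constants may depend on $N$ and on the data. They are uniform when $c$ is bounded and $V\in\mO$ has bounded norm $\|V\|_5$. By Theorem \ref{loc}(1), the velocity of a minimizing arc of duration at least $\tau$ is bounded in $L^2$ on each unit interval. Such arcs are therefore uniformly $\frac12$-H\"older.

\subsection{The critical value}

The lattice $\Gamma$ contains a vector with nonzero time component. By compactness, any two points of $\mD$ are joined by a straight arc of bounded speed and of bounded duration, which we may take at least $n_0$. This arc lies in $K$ if its endpoints do. Since closed arcs have nonnegative action, the actions of all arcs are bounded below, and $\Phi_c$ is bounded.

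The functions $\mA^n_c$ are locally Lipschitz where they are finite, uniformly in $n\ge n_0$. Indeed, to move the initial point of a minimizing arc by a small vector $h$, add $(1-t)h$ on the first unit of time. Then, if necessary, project along $k_0$ to bring $x$ back into $[-3\rho,1+3\rho]$. The projection does not increase the kinetic energy, so the total cost is $O(|h|)$. The final point is treated in the same way. Hence $\Phi_c$ is Lipschitz.

The function $\alpha(c,V)$ is a supremum of affine functions of $V$. It is convex in $V$, and $1$-Lipschitz for the uniform norm. Testing with straight closed arcs whose velocity is close to $c$ gives $|\alpha|\le\sup|V|$. The function $\alpha(c)+\frac12|c|^2$ is convex in $c$, so $\alpha$ is locally Lipschitz in $c$.

\begin{lem}\label{onK}
For $V\in\mO$, the number $\alpha(c,V)$ depends only on the restriction of $V$ to $K$.
\end{lem}

\begin{proof}
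Iterate a closed arc many times, and replace the result by a minimizing arc with the same endpoints. By Lemma \ref{middle}, we can discard its two ends and close it up inside $K$, at a bounded cost. So the infimum defining $\alpha$ may be restricted to closed arcs in $K$.
\end{proof}

\subsection{Uniqueness of the limit measure}

Let $\mU$ be the set of $V\in\mO$ such that $h\mapsto\alpha(c,V+he)$ is differentiable at $0$, for each $c\in\mC$ and each real trigonometric monomial $e$. For fixed $c$ and $e$, this condition is the intersection over $j\geq1$ of the open conditions
$$\exists\,h>0:\quad\alpha(c,V+he)+\alpha(c,V-he)-2\alpha(c,V)<h/j.$$
It is dense, because a convex function of one variable is differentiable almost everywhere. So $\mU$ is a dense $G_\delta$.

Let $V\in\mU$ and $c\in\mC$. Consider any sequence of minimizing arcs with integer durations $n\to\infty$, endpoints in $\Sigma$, and actions $o(n)$. Such sequences exist by the definition of $\alpha$. Let $\mu$ be a weak limit of their normalized occupation measures on $\mD$. By Lemma \ref{middle}, $\mu$ is supported in $K$. Closing up the arcs gives
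$$\alpha(c,V+he)\ge\alpha(c,V)+h\int e\,d\mu\qquad(h\in\R).$$
Hence $\int e\,d\mu$ is the derivative of $\alpha$ in the direction $e$. Since $K$ embeds in $\T^{N+1}$, the measure $\mu$ is the same for all such sequences.

The time marginal of $\mu$ is the Lebesgue measure, so we can choose $z=z_c$ in $\supp\mu\cap\Sigma$. With the H\"older bound, we obtain the following property.

\begin{quote}
$(*)$ For each $\delta>0$, the arcs of any sequence as above are $\delta$-close to $z$ at a proportion of the integer times which is bounded below as $n\to\infty$.
\end{quote}

If $V'\in\mO$ coincides with $V$ on $K$, then $\alpha(c,V'+he)=\alpha(c,V+he)$ for small $h$, by Lemma \ref{onK}. So $V'\in\mU$, with the same $\alpha$ and the same $\mu$. This proves item (3) of Theorem \ref{bar}.

\subsection{Splitting of long arcs}

We prove item (1). Fix $\delta>0$ and $n_1\ge n_0$, and take a sequence of arcs as in $(*)$. On each of them we can select at least $\beta n$ integer times, separated by at least $n_1$, at which it is $\delta$-close to $z$. Here $\beta>0$ does not depend on $n$. The pieces between consecutive selected times have total action at most $o(n)$, because the two end pieces have actions bounded below. One of the pieces thus has action at most $o(1)$. Moving its endpoints to $z$ costs $O(\delta)$. Hence there are arbitrarily long loops at $z$ of arbitrarily small action. By inserting them, we see that the infima defining $u^\pm_c$ are approached by arbitrarily long arcs.

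Next, for each $\eps>0$ there is $n_1$ such that
\begin{equation}\label{lower}
\mA^n_c(\xi,\xi')\ge u^+_c(\xi)+u^-_c(\xi')-\eps\qquad(n\ge n_1,\ \xi,\xi'\in\Sigma).
\end{equation}
Otherwise there would be arbitrarily long minimizing arcs of bounded action violating this inequality. By $(*)$ they pass arbitrarily close to $z$, at integer times at distance at least $n_0$ from both ends. Cutting them there, and using that $\Phi_c$ is Lipschitz, gives a contradiction.

Conversely, concatenation at $z$ gives, for each pair $(\xi,\xi')$, some $n\ge n_1$ with $\mA^n_c(\xi,\xi')\le u^+_c(\xi)+u^-_c(\xi')+\eps/2$. By compactness and the uniform Lipschitz bound, finitely many values of $n$ suffice for all pairs, with $\eps$ in place of $\eps/2$. This proves (1).

\subsection{Continuity}

We prove item (2) for $u^-_c$; the case of $u^+_c$ is symmetric. Let $V_j\to V$ in $\mU$, and let $u_j$ be the corresponding functions, for any choices of base points. Along a subsequence they converge uniformly to a function $u$. For fixed $n$, the functions $\mA^n_c$ converge too. Passing to the limit in the triangle inequality gives
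\begin{equation}\label{sub}
u(\xi')\le u(\xi)+\Phi_c(\xi,\xi').
\end{equation}

Fix $\xi'$ and $\eps$, and let $n_1$ be as in \eqref{lower} for $V$. Take long arcs which almost realize $u_j(\xi')$, and cut them $n_1$ units of time before their end. In the limit we find $\xi$ such that $u(\xi')\ge u(\xi)+\mA^{n_1}_c(\xi,\xi')$. By \eqref{lower} and \eqref{sub},
$$u(\xi')\ge u(\xi)+\Phi_c(\xi,z)+u^-_c(\xi')-\eps\ge u(z)+u^-_c(\xi')-\eps.$$
Together with \eqref{sub} for $\xi=z$, this shows that $u=u(z)+u^-_c$. The independence of the base point is the case $V_j=V$.\qed

\section{Generic existence of transitions}\label{s:gen}

We prove Theorem \ref{gen}. Openness follows from Theorem \ref{bar}(2). For density, fix $V\in\mU$. We will perturb $V$ in a finite-dimensional family, independent of $q$, in which each of the $q$ transitions fails on a set of measure $O(q^{-2})$. Each pair of neighbouring classes is treated separately, so we need no regularity of the barriers with respect to $c$.

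We write $s=1/q$, and we let $(c,c')$ be one of the pairs $(c_{j-1},c_j)$, so that $|c-c'|\le Cs$. The constants below are independent of $q$ and $j$, and they are uniform for potentials of $\mU$ near $V$. We write $F=F_{c,c'}$ and $\tilde F=\tilde F_{c,c'}$.

\subsection{Connections}

A \emph{connection at} $y\in S$ is a pair of minimizing arcs of durations at least $3n_0$, of total action at most $F(y)+s$. The first one, for the class $c$, goes from $z_c$ to $y^+$ and ends at time $0$. The second one, for the class $c'$, starts from $y^-$ at time $0$ and goes to $z_{c'}$. Connections exist by Theorem \ref{bar}(1). We denote by $\gamma$ the curve in $\T^N$ obtained by concatenation.

Let $t_-<0$ be the last time at which the first arc has $x=1-2\rho$. Let $t_+>0$ be the first time at which the second arc has $x=2\rho$. On $[t_-,0]$ and on $[0,t_+]$ the arcs are in a band, so $|t_\pm|<\tau$ by Theorem \ref{loc}(2). By Theorem \ref{loc}(3) with $b=2\rho$,
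\begin{equation}\label{once}
\operatorname{dist}\big(x(\gamma(t),t),\Z\big)>\rho\qquad\text{for }t\notin[t_-,t_+].
\end{equation}

\begin{lem}\label{continuum}
Let $r_0=\rho/(4W)$. If there is no transition $c\to c'$, then there is a compact connected set $Y\subset\{\operatorname{dist}(x(\cdot,0),\Z)\le\rho/2\}$, of diameter at least $r_0$, on which $F\le\min_SF+Cs$.
\end{lem}

\begin{proof}
Take a connection at a minimum point of $F$. Between $t_-$ and $t_+$, the angle $x$ crosses $0\bmod 1$. By Theorem \ref{loc}(1), there is an integer time in $[t_-,t_+]$ at which $\gamma$ is at a point $y_0$ with $\operatorname{dist}(x(y_0,0),\Z)\le\rho/4$. Cut $\gamma$ at this time instead of time $0$. The piece which is transferred from one arc to the other lies over the band, so the two new curves are again arcs in $\mD$. Their durations are at least $n_0$. The piece has duration less than $\tau$, and $\alpha$ is Lipschitz in $c$, so the total action changes by at most $Cs$. Thus $F(y_0)\le\min_SF+Cs$.

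Let $B_0$ be the closed ball of radius $r_0$ centred at $y_0$. On it we have $\operatorname{dist}(x(\cdot,0),\Z)\le\rho/2$. Let $Y$ be the connected component of $y_0$ in the compact set
$$Z=\{y\in B_0:\tilde F(y)\le\tilde F(y_0)\}.$$
On $Z$ we have $F\le\min_SF+Cs$. Suppose that $Y$ does not meet $\partial B_0$. Then $Y$ is contained in a subset of $Z$ which is open and closed in $Z$ and disjoint from $\partial B_0$. A small neighbourhood $O$ of this subset has $\partial O\subset B_0\setminus Z$, and so defines a transition. Therefore $Y$ meets $\partial B_0$.
\end{proof}

\subsection{The perturbation}

Let $\delta>0$ be small. Choose a $\delta$-dense set of points $y_1,\dots,y_\nu$ in $\{\operatorname{dist}(x(\cdot,0),\Z)\le\rho/2\}$. Choose smooth functions $\varphi_i:\T^{N+1}\to[0,1]$, equal to $1$ within distance $2\delta$ of $(y_i,0)$ and vanishing at distance $3\delta$ or more. For small $\delta$, they are supported in $\{\operatorname{dist}(x,\Z)<\rho\}$, hence away from $K$. We consider
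$$V_\lambda=V+\sum_i\lambda_i\varphi_i,$$
where $\lambda$ ranges over an arbitrarily small cube $E\subset\R^\nu$ centred at $0$. By Theorem \ref{bar}(3), $V_\lambda\in\mU$, and $\alpha(c)$, $\alpha(c')$, $z_c$, $z_{c'}$ do not depend on $\lambda$. We write $F_\lambda$ for the function $F$ of $V_\lambda$, and we set $\psi(\lambda)=-\min_SF_\lambda$.

To a connection $\gamma$ we attach the vector $G(\gamma)\in\R^\nu$ with coordinates
$$G_i(\gamma)=\int\varphi_i(\gamma(t),t)\,dt.$$
By \eqref{once}, $0\le G_i\le2\tau$. The H\"older bound gives two further facts, with $C$ independent of $\delta$.
\begin{itemize}
\item[(a)] If $\gamma(0)$ is $\delta$-close to $y_i$, then $G_i(\gamma)\ge\delta^2/C$.
\item[(b)] If $G_i(\gamma)>0$, then $y_i$ is $C\sqrt\delta$-close to $\gamma(n)$ for some integer $n$ with $|n|\le\tau+1$.
\end{itemize}

Suppose that $V_\lambda$ has no transition $c\to c'$, and let $Y$ be given by Lemma \ref{continuum}. Let $\gamma$ be a connection for $V_\lambda$ at a point of $Y$. Its action is at most $-\psi(\lambda)+Cs$. When $\lambda$ is replaced by $\lambda'$, this action decreases by $G(\gamma)\cdot(\lambda'-\lambda)$, and it remains at least $-\psi(\lambda')$. Hence
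\begin{equation}\label{slope}
\psi(\lambda')\ge\psi(\lambda)+G(\gamma)\cdot(\lambda'-\lambda)-Cs\qquad(\lambda'\in E).
\end{equation}

We choose inductively five connections $\gamma^1,\dots,\gamma^5$ at points of $Y$. Suppose that $m\le4$ of them have been chosen. Consider the points which are $\delta$-close to some $y_i$ for which one of $G_i(\gamma^1),\dots,G_i(\gamma^m)$ is positive. By (b), they are covered by $4(2\tau+3)$ balls of radius $C\sqrt\delta$. We fix $\delta$ so small that the diameters of these balls add up to less than $r_0$. Then the balls cannot cover the connected set $Y$. Take $\gamma^{m+1}$ at a point of $Y$ outside them, and an index $i$ such that $y_i$ is $\delta$-close to this point. By (a),
$$G_i(\gamma^{m+1})\ge\delta^2/C,\qquad G_i(\gamma^1)=\dots=G_i(\gamma^m)=0.$$
So each vector $G(\gamma^{m+1})$ is at distance at least $\delta^2/C$ from the span of the previous ones. The five vectors are the vertices of a $4$-simplex whose volume is bounded below independently of $q$, $j$ and $\lambda$. They all satisfy \eqref{slope}.

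By Lemma \ref{slopes} below, the set of $\lambda\in E$ for which the transition $c\to c'$ fails has outer measure at most $C's^2$, where $C'$ is independent of $q$ and $j$. The union of these sets over the $q$ pairs has outer measure at most $C'/q$. For large $q$ it does not cover $E$. Since $E$ is arbitrarily small, density follows.\qed

\appendix
\section{Approximate slopes}

The following lemma is a quantitative form of the fact that a convex function rarely has a large subdifferential. The proof uses Minty's change of variables, see \cite{AA}.

Let $E\subset\R^\nu$ be a cube, let $\psi:E\to\R$ be a function, and let $0<\eps\le1$. We call $G\in\R^\nu$ an \emph{$\eps$-slope} at $\lambda$ if
$$\psi(\lambda')\ge\psi(\lambda)+G\cdot(\lambda'-\lambda)-\eps\qquad(\lambda'\in E).$$

\begin{lem}\label{slopes}
Let $E_0$ be the set of points which admit five $\eps$-slopes, of norm at most $R$, spanning a $4$-simplex of volume at least $v>0$. Then $E_0$ has outer measure at most $C\eps^2$, where $C$ depends only on $E$, $R$ and $v$.
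\end{lem}

\begin{proof}
For $\lambda\in E_0$, let $T_\lambda$ be such a simplex. All its points are $\eps$-slopes at $\lambda$. If $G\in T_\lambda$ and $G'\in T_{\lambda'}$, adding the two defining inequalities gives $(G-G')\cdot(\lambda-\lambda')\ge-2\eps$. When $|\lambda-\lambda'|\ge2\sqrt\eps$, it follows that
$$|(\lambda+G)-(\lambda'+G')|\ge|\lambda-\lambda'|-\frac{2\eps}{|\lambda-\lambda'|}\ge\sqrt\eps.$$
Take a maximal $2\sqrt\eps$-separated subset of $E_0$. For $\lambda$ in this subset, the open $\frac12\sqrt\eps$-neighbourhoods of the simplices $\lambda+T_\lambda$ are disjoint and lie in a fixed bounded set. Each has volume at least $C^{-1}\eps^{(\nu-4)/2}$. The subset therefore has at most $C\eps^{-(\nu-4)/2}$ points. The balls of radius $2\sqrt\eps$ centred at these points cover $E_0$, and their total volume is at most $C\eps^2$.
\end{proof}

\begin{thebibliography}{BKZ}
\bibitem[AA]{AA} G. Alberti, L. Ambrosio, A geometrical approach to monotone functions in $\R^n$, Math. Z. 230 (1999).
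\bibitem[Ar]{Ar} V. I. Arnold, Instability of dynamical systems with several degrees of freedom, Soviet Math. Dokl. 5 (1964).
\bibitem[Ba]{Ba} D. M. Basko, Weak chaos in the disordered nonlinear Schr\"odinger chain: destruction of Anderson localization by Arnold diffusion, Ann. Physics 326 (2011).
\bibitem[Be]{Be} P. Bernard, The dynamics of pseudographs in convex Hamiltonian systems, J. Amer. Math. Soc. 21 (2008).
\bibitem[BC]{BC} P. Bernard, G. Contreras, A generic property of families of Lagrangian systems, Ann. of Math. 167 (2008).
\bibitem[BKZ]{BKZ} P. Bernard, V. Kaloshin, K. Zhang, Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders, Acta Math. 217 (2016); arXiv:1701.05445.
\bibitem[Bs]{Bs} U. Bessi, An approach to Arnold's diffusion through the calculus of variations, Nonlinear Anal. 26 (1996).
\bibitem[BiC]{BiC} L. Biasco, L. Chierchia, On the topology of nearly-integrable Hamiltonians at simple resonances, Nonlinearity 33 (2020).
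\bibitem[CX]{CX} C.-Q. Cheng, J. Xue, Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of freedom, arXiv:1503.04153.
\bibitem[CY]{CY} C.-Q. Cheng, J. Yan, Existence of diffusion orbits in a priori unstable Hamiltonian systems, J. Differential Geom. 67 (2004).
\bibitem[Du]{Du} J. Du, Generic linear momentum escape for twist maps, arXiv:2611.00254.
\bibitem[GG]{GG} F. Giuliani, M. Guardia, Arnold diffusion in Hamiltonian systems on infinite lattices, Comm. Pure Appl. Math. 77 (2024).
\bibitem[Gu]{Gu} A. Gulkanov, The Arnold diffusion conjecture for generic analytic Hamiltonian systems with three or more degrees of freedom, arXiv:2612.36634.
\bibitem[KLS]{KLS} V. Kaloshin, M. Levi, M. Saprykina, Arnol'd diffusion in a pendulum lattice, Comm. Pure Appl. Math. 67 (2014).
\bibitem[KZ]{KZ} V. Kaloshin, K. Zhang, Arnold diffusion for smooth systems of two and a half degrees of freedom, Ann. of Math. Studies 208, Princeton, 2020.
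\bibitem[Mn]{Mn} R. Ma\~n\'e, Generic properties and problems of minimizing measures of Lagrangian systems, Nonlinearity 9 (1996).
\bibitem[Ma1]{Ma1} J. N. Mather, Variational construction of connecting orbits, Ann. Inst. Fourier 43 (1993).
\bibitem[Ma2]{Ma2} J. N. Mather, Arnold diffusion I: announcement of results, J. Math. Sci. 124 (2004).
\bibitem[Po]{Po} J. P\"oschel, Small divisors with spatial structure in infinite dimensional Hamiltonian systems, Comm. Math. Phys. 127 (1990).
\end{thebibliography}

\end{document}
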